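\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\hh}{\mathfrak h}
\newcommand{\sh}{\mathsf h}
\newcommand{\sF}{\mathsf F}
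\newcommand{\ba}{\mathbf a}
\newcommand{\bu}{\mathbf u}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\mathrm e}
\newcommand{\ri}{\mathrm i}
\newcommand{\D}{\mathrm d}
\newcommand{\Pf}{P_{\mathrm f}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\remend}{\hfill$\diamond$}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}

\title{The Translation Invariant Polaron Model:\\
The Continuous Spectrum Above the Two-boson Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the fiber Hamiltonians of a particle linearly coupled to a massive Bose field, at arbitrary coupling strength and total momentum. M{\o}ller and Rasmussen excluded singular continuous spectrum below the two-boson threshold. We remove the energy restriction for a class of polaron models in dimension at least two, which includes Fr\"ohlich's Hamiltonian without cutoffs. The thresholds form a closed countable set. Non-threshold eigenvalues have finite multiplicity and accumulate only at thresholds, embedded mass shells are real analytic away from a closed countable set of energies, and the singular continuous spectrum is empty. For general boson dispersion relations we stay below the two-boson threshold, where we dispense with rotation invariance and need only one derivative of the coupling function. The main tool is a Rellich type theorem with several centres and an operator valued energy, proved by induction over the energy.
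\end{abstract}

\tableofcontents

\section{Introduction and Results}

This paper takes up the analysis of the continuous energy-momentum spectrum carried out by M{\o}ller and Rasmussen in \cite{MR}. The Hamiltonians in question describe one particle linearly coupled to a massive scalar field. They include Nelson's model \cite{Ne} and H.~Fr\"ohlich's polaron model \cite{FrH}, in which the bosons are optical phonons whose energy does not depend on their momentum. The bottom of the spectrum was analyzed in \cite{M1,M2}.

For all couplings and total momenta, it is proved in \cite{MR} that there is no singular continuous spectrum below the two-boson threshold, and that eigenvalues in this region can accumulate only at a discrete set of energies. Dybalski and M{\o}ller \cite{DM} went on to prove asymptotic completeness in the same region. Earlier weak coupling results \cite{AMZ,Mi} are also confined to it. Duerinckx and Shirley \cite{DS} crossed the two-boson threshold at weak coupling. They obtain absolutely continuous spectrum for total momenta above a critical value, in certain energy windows that avoid the thresholds, and they list the extension to large coupling as an open problem. All of these papers use an ultraviolet cutoff. Recent work on the Fr\"ohlich Hamiltonian without cutoff, such as \cite{LMM,Mit,MS,Sch}, concerns the spectrum at or below the edge of the continuum. We know of no earlier result that excludes singular continuous spectrum above the two-boson threshold at arbitrary coupling.

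There are two obstacles at higher energies. \textbf{(A)} Embedded mass shells may exist, and they create new thresholds. As explained in \cite[Subsection~1.4]{MR}, one needs these shells to be real analytic. Analyticity was obtained for dispersive two-body systems in \cite{EMR}, starting from a Mourre estimate and an analytic deformation. \textbf{(B)} A dressed particle can bounce between two bosons that are arbitrarily far apart. It is therefore unclear what a conjugate operator should look like.

Our purpose is to overcome both obstacles when the boson dispersion relation is constant. We obtain in particular that the Fr\"ohlich Hamiltonian
\begin{equation}\label{Frohlich}
H(\xi)=(\xi-\Pf)^2+N+\sqrt\alpha\int_{\RR^3}\frac{a^*(k)+a(k)}{|k|}\,\D k
\end{equation}
has empty singular continuous spectrum for every $\alpha\ge0$ and every $\xi\in\RR^3$. For general dispersion relations we prove that the spectral conclusions of \cite{MR} at fixed total momentum hold without rotation invariance, as was expected in \cite[Subsection~1.4]{MR}.

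The rest of this section contains the model, the results and an informal account of the method. Section~\ref{Sec-Tools} collects the tools used throughout. Section~\ref{Sec-Helm} treats the Helmholtz equation with several sources, and Section~\ref{Sec-Pol} proves the theorems on the polaron. Section~\ref{Sec-Gen} deals with general dispersion relations and depends only on Section~\ref{Sec-Tools}.

\subsection{The Fiber Hamiltonians}

Let $\hh=L^2(\RR^\nu)$ and let $\cF$ be the bosonic Fock space over $\hh$. We write $N$ for the number operator, $\Pf=\D\Gamma(k)$ for the field momentum, and $\phi(g)=a^*(g)+a(g)$. The Hamiltonian at total momentum $\xi\in\RR^\nu$ is
\[
H(\xi)=H_0(\xi)+\phi(g),\qquad H_0(\xi)=\Omega(\xi-\Pf)+\D\Gamma(\omega).
\]
After the Lee-Low-Pines transformation, the full Hamiltonian is $H=\int^\oplus H(\xi)\,\D\xi$.

We put $\la k\ra=(1+|k|^2)^{1/2}$. A \emph{tube} is a set $\TT_\tau=\{q\in\CC^\nu\mid|\im q|<\tau\}$ with $\tau>0$. For complex $q$ we write $q^2=\sum_jq_j^2$. All Hilbert spaces are separable. The following is assumed throughout.

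\begin{condition}[Standing Conditions]\label{Cond-S}
There are $s_\Omega\in[0,2]$ and $C>0$ such that, with $w(k)=\la k\ra^{s_\Omega/2}$:
\begin{itemize}
\item[\textbf{(S1)}] $\omega$ is real analytic and $\inf\omega>0$.
\item[\textbf{(S2)}] On $\RR^\nu$ we have $\Omega\ge0$ and $w^2\le C(1+\Omega)$. Moreover, $\Omega$ extends holomorphically to a tube, where $|\Omega(q)|\le Cw(\re q)^2$.
\item[\textbf{(S3)}] $g/w\in L^2(\RR^\nu)$.
\item[\textbf{(S4)}] Either $s_\Omega>0$, or $\omega(k)\to\infty$ as $|k|\to\infty$.
\end{itemize}
\end{condition}

Then $H(\xi)$ is defined as a form sum, cf.\ Lemma~\ref{Lem-Form}. We set $\Sigma_0(\xi)=\inf\sigma(H(\xi))$ and $\Sigma_0=\inf_\xi\Sigma_0(\xi)$. The $n$-boson threshold is
\[
\Sigma_0^{(n)}(\xi)=\inf_{k_1,\dots,k_n}\bigl\{\Sigma_0(\xi-k_1-\dots-k_n)+\omega(k_1)+\dots+\omega(k_n)\bigr\}.
\]

\begin{condition}[Polaron Models]\label{Cond-P} We impose:
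\begin{itemize}
\item[\textbf{(P1)}] $\nu\ge2$ and $\omega\equiv1$.
\item[\textbf{(P2)}] $\Omega$ and $g$ are invariant under $\mathrm O(\nu)$.
\item[\textbf{(P3)}] $g=\beta g_0$, where $\beta\in L^2+L^\infty$ and $1/\beta\in L^\infty$, while $g_0$ is holomorphic in a tube $\TT_\tau$ and $\sup_{|b|<\tau}\|g_0(\cdot+\ri b)/w\|_{L^2}<\infty$.
\end{itemize}
\end{condition}

\begin{remark}
Both $\Omega(\eta)=\eta^2$ and $\Omega(\eta)=\sqrt{\eta^2+1}$ satisfy (S2). The Fr\"ohlich model in dimension $\nu\ge2$ has $\Omega(\eta)=\eta^2$ and $g(k)=\sqrt\alpha\,|k|^{-(\nu-1)/2}$. It satisfies both conditions, with $g_0(k)=\sqrt\alpha\,\la k\ra^{-(\nu-1)/2}$. One may multiply $g$ by a Gaussian, or by any radial measurable function that is bounded above and below by positive constants.\remend
\end{remark}

\subsection{The Results}

We first describe the thresholds of a polaron model. Isolated and embedded eigenvalues are treated on the same footing.

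\begin{definition}\label{Def-Reg}
An energy $E$ is \emph{regular} if there are an open interval $I\ni E$ and real analytic functions $0<r_1<\dots<r_n$ on $I$, where $n\ge0$, with the following properties. The derivatives $r_j'$ have no zeros. A number $\lambda\in I$ is an eigenvalue of $H(\xi)$ if and only if $|\xi|=r_j(\lambda)$ for some $j$. Its multiplicity is then finite and depends only on $j$.
\end{definition}

Near a regular energy the joint point spectrum thus consists of finitely many disjoint real analytic mass shells with non-zero group velocity. Let $\cC$ be the set of energies that are not regular, and define the \emph{threshold set}
\[
\cT=\{E+n\mid E\in\cC,\ n=1,2,\dots\}.
\]
It does not depend on the total momentum. Our first theorem says that it is small. In particular, embedded mass shells are real analytic outside a closed countable set of energies.

\begin{theorem}\label{Thm-thr}
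Assume Conditions~\ref{Cond-S} and~\ref{Cond-P}. The sets $\cC$ and $\cT$ are closed and at most countable, and every accumulation point of $\cC$ belongs to $\cT$.
\end{theorem}

The next two theorems describe the singular spectrum on the whole real line.

\begin{theorem}\label{Thm-pp}
Assume Conditions~\ref{Cond-S} and~\ref{Cond-P}, and let $\xi\in\RR^\nu$. The eigenvalues of $H(\xi)$ outside $\cT$ have finite multiplicity, and every accumulation point of eigenvalues belongs to $\cT$.
\end{theorem}

\begin{theorem}\label{Thm-sc}
Assume Conditions~\ref{Cond-S} and~\ref{Cond-P}. Then
\[
\forall\xi\in\RR^\nu:\quad\sigma_{\mathrm{sc}}(H(\xi))=\emptyset .
\]
Moreover, $\sigma_{\mathrm{sc}}(H)=\emptyset$.
\end{theorem}

The essential spectrum of \eqref{Frohlich} is $[\Sigma_0+1,\infty)$, see \cite[Lemma~1.1]{LMM}. By the three theorems, this half-line is also its absolutely continuous spectrum.

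We now drop Condition~\ref{Cond-P} and allow any $\nu\ge1$. Put
\[
H^{(1)}(\xi;k)=H(\xi-k)+\omega(k).
\]
Let $\cT^{(1)}(\xi)$ be the set of $E<\Sigma_0^{(2)}(\xi)$ for which there are $k\in\RR^\nu$ and eigenvectors $\psi_1,\dots,\psi_n$ of $H^{(1)}(\xi;k)$, with $n\geq 1$ and common eigenvalue $E$, such that
\begin{equation}\label{ZeroVel}
\sum_{j=1}^n\bigl\la\psi_j,\bigl(\nabla\omega(k)-\nabla\Omega(\xi-k-\Pf)\bigr)\psi_j\bigr\ra=0 .
\end{equation}
On a mass shell $S$ without crossings, this is the usual condition $\nabla\omega(k)=\nabla S(\xi-k)$. Let $\mathrm{Exc}(\xi)=\emptyset$ if $g\in H^1_{\mathrm{loc}}(\RR^\nu)$, and let $\mathrm{Exc}(\xi)=\sigma(H^{(1)}(\xi;0))$ otherwise.

\begin{theorem}\label{Thm-gen}
Assume Condition~\ref{Cond-S} and $g\in H^1_{\mathrm{loc}}(\RR^\nu\setminus\{0\})$. Let $\xi\in\RR^\nu$. In the interval $(-\infty,\Sigma_0^{(2)}(\xi))$ the following holds.
\begin{enumerate}
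\item[\textup{(i)}] The set $\cT^{(1)}(\xi)\cup\mathrm{Exc}(\xi)$ has no accumulation point.
\item[\textup{(ii)}] Outside this set, the eigenvalues of $H(\xi)$ have finite multiplicity and do not accumulate.
\item[\textup{(iii)}] $H(\xi)$ has no singular continuous spectrum.
\end{enumerate}
\end{theorem}

\begin{remark}
1) The counterpart of Theorem~\ref{Thm-gen}~(iii) in \cite{MR} requires $\omega$, $\Omega$ and $g$ to be rotation invariant, $g\in L^2$, and two derivatives of $g$. The tube in (S2) is more than the real analyticity stated there. It ensures that $H(\xi)$ is an analytic family, a property that \cite{MR} uses as well.

2) Above the two-boson threshold we do not treat non-constant $\omega$, dimension one, or compactly supported $g$. We do not prove a Mourre estimate for $H(\xi)$, a limiting absorption principle, or asymptotic completeness.\remend
\end{remark}

\subsection{A Rellich Point of View}

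This subsection is only a guide to the proofs. Let $\psi$ be an eigenvector of a polaron Hamiltonian $H(\xi)$, with eigenvalue $E$. Remove one phonon and take its position as the origin. What remains is a square integrable state $u$ of the full system. It solves $(H-(E-1))u=f$, where the source $f$ lives where the particle is near the origin. If $u$ decays in the particle position, then all phonons in $\psi$ are close to the particle, and we gain compactness.

To prove that $u$ decays, remove a second phonon, at a point $x$. The energy drops by one more unit, and the source now has two centres. We are led to the following claim: if the source is concentrated near finitely many centres, then so is every square integrable solution, uniformly in the positions of the centres. This is clear below $\Sigma_0$. Suppose it holds one unit below the energy at hand. Then a particle that is far from the centres must be close to each of its phonons. It therefore travels as a bound state and obeys a Helmholtz equation. For $\nu\ge2$, the Helmholtz equation cannot hold a wave between distant centres without radiating to infinity. This closes the induction.

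Three refinements are needed. First, decay is expressed by an identity that is holomorphic in the energy, and this yields the analyticity of embedded shells. Secondly, the energy is allowed to be a self-adjoint operator whose spectrum has measure zero. Singular continuous subspaces can then be treated like eigenvectors. Thirdly, we remove phonons with $\beta(k)^{-1}a(k)$ instead of $a(k)$. This makes the sources decay exponentially even for Fr\"ohlich's long range coupling.

Several ingredients have a history. The pull-through formula was used for these models in \cite{FrJ}, and as a source of compactness in, e.g., \cite{Ge}. Induction in steps of the boson mass is used for confined systems in \cite{DG}. Decay of non-radiating solutions, and its proof by division in Fourier space, go back to \cite{Re,Ho1,Ag}. Splitting the far fields of separated sources is studied in inverse scattering, see \cite{GS}. In Section~\ref{Sec-Gen}, the use of real analytic geometry for thresholds follows \cite{GN,MR}. The projections that almost commute with a singular operator in trace norm come from \cite{CP,Vo}.

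\section{The Pull-through Formula and Operator Valued Energies}\label{Sec-Tools}

In this section we put the pull-through formula in a form that involves only bounded operators. We also introduce the calculus in which decay will be expressed.

\subsection{Resolvents and the Pull-through Formula}

Write $w_q=w(q-\Pf)$. The first estimate below is a version of the Lieb-Yamazaki bound \cite{LY}.

\begin{lemma}\label{Lem-Form}
For $q\in\RR^\nu$ we have
\begin{equation}\label{FormBound}
|\la\psi,\phi(g)\psi\ra|\le4\|g/w\|\,\|w_q\psi\|\,\|(N+1)^{1/2}\psi\| .
\end{equation}
The form $H(q)$ is closed on the form domain of $H_0(0)$, and there is $c>0$ such that $H(q)+c\ge\frac12(H_0(q)+1)$ for all $q$. The function $R(q)=(H(q)+c)^{-1}$ extends holomorphically to a tube, in which
\begin{equation}\label{ResBounds}
\bigl\|(H_0(\re q)+1)^{\frac12}R(q)(H_0(\re q)+1)^{\frac12}\bigr\|\le C,\qquad
\|R(q')R(q)\|\le\frac{C}{w(\re(q-q'))}.
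\end{equation}
\end{lemma}

\begin{proof}
We have $w_{q-k}a(k)=a(k)w_q$ and $w(k)\le w_q+w_{q-k}\le2w_qw_{q-k}$. Inserting $(w_q+w_{q-k})^{-1}(w_q+w_{q-k})$, we get
\[
w(k)|\la\psi,a(k)\psi\ra|\le\|w_q\psi\|\,\|a(k)\psi\|+\|(N+1)^{\frac12}\psi\|\,\|(N+1)^{-\frac12}a(k)w_q\psi\| .
\]
The Cauchy-Schwarz inequality in $k$ gives \eqref{FormBound}. Split $g$ into a square integrable part and a part for which $\|g/w\|$ is small. It follows that $\phi(g)$ is infinitesimally form bounded by $H_0(q)$, uniformly in $q$. This proves the second claim.

Cauchy's estimate gives $|\Omega(\eta+\zeta)-\Omega(\eta)|\le C|\zeta|w(\eta)^2$ for real $\eta$ and small complex $\zeta$. Hence the Neumann series for $R(q+\zeta)$ converges, in the first norm in \eqref{ResBounds}, on a ball whose radius does not depend on $q\in\RR^\nu$. The second bound follows from the first and from $\|w_{q-k}^{-1}w_q^{-1}\|\le2/w(k)$.
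\end{proof}

We fix this $c$ and set
\[
P(q,z)=1-(z+c)R(q).
\]
For real $q$ this equals $(H(q)-z)R(q)$. Let $(\ba\psi)(k)=a(k)\psi$, so that $\ba$ maps the domain of $N^{1/2}$ into $\hh\otimes\cF=L^2(\RR^\nu_k;\cF)$ and $\ba^*\ba=N$. Define operators from $\cF$ to $\hh\otimes\cF$ by
\begin{gather*}
(B(q)\psi)(k)=a(k)R(q)\psi,\qquad(B'(q)\psi)(k)=R(q-k)a(k)\psi,\\
(G(q)\psi)(k)=g(k)R(q-k)R(q)\psi .
\end{gather*}
By \eqref{ResBounds} they are bounded holomorphic functions of $q$ in a tube, and $\|G(q)\|\le C\|g/w\|$.

\begin{lemma}
For $q\in\RR^\nu$ and $z\in\CC$ we have
\begin{equation}\label{PT}
P(q-k,z-\omega(k))\,B(q)=B'(q)P(q,z)-G(q).
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $g\in L^2$. On the core $\Gamma_{\mathrm{fin}}(C_0^\infty(\RR^\nu))$, the commutation relations give
\[
(H(q-k)+\omega(k)-z)a(k)=a(k)(H(q)-z)-g(k).
\]
Multiplying by $R(q-k)$ gives \eqref{PT} on a dense set. Both sides are continuous from $\cF$ to $L^2_{\mathrm{loc}}(\RR^\nu;\cF)$, so \eqref{PT} holds on $\cF$. In general, replace $g$ by $g\one_{|k|\le n}$ and let $n\to\infty$. By \eqref{FormBound}, the resolvents converge in the first norm in \eqref{ResBounds}, uniformly in $q$.
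\end{proof}

For an orthogonal projection $\pi$ on $\hh$, write $\bar\pi=1-\pi$, and use the same symbol for $\bar\pi\otimes1$. A bounded subset of $\hh\otimes\cK$ is called \emph{tight} if $\|\bar\pi v\|$ can be made uniformly small on it by a choice of $\pi$ with finite rank. Precompact sets are tight. Tightness is preserved by finite sums, by uniform approximation, and by operators $A\otimes1$ with $A$ bounded. If $A$ is compact, then $A\otimes1$ maps bounded sets to tight sets.

Since $1-\Gamma(\pi)\le\D\Gamma(\bar\pi)$, every orthogonal projection $\pi$ satisfies
\begin{equation}\label{Trunc}
\|\psi-\Gamma(\pi)\one_{N\le n}\psi\|\le\|\bar\pi\ba\psi\|+n^{-1/2}\|\ba\psi\| .
\end{equation}
If $\pi$ has finite rank, then so has $\Gamma(\pi)\one_{N\le n}$. This proves:

\begin{lemma}\label{Lem-Tight}
A bounded subset of $\cF$ whose image under $\ba$ is tight is precompact.
\end{lemma}

\subsection{Thin Operators and the Rellich Property}

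A bounded self-adjoint operator $M$ on a Hilbert space $\cM$ is called \emph{thin} if $\sigma(M)$ has Lebesgue measure zero. Its spectrum can then be covered by finitely many disjoint intervals of arbitrarily small total length. The main example comes from a compact null set $K\subset\RR$:
\begin{equation}\label{Psi}
\cM=\Ran\one_K(H(\xi)),\qquad M=H(\xi)|_\cM,\qquad\Psi\colon\cM\to\cF\ \text{the inclusion}.
\end{equation}

\begin{lemma}\label{Lem-Crit}
Suppose $\Psi$ is compact for every compact null set $K$ in an open interval $I$. Then $H(\xi)$ has no singular continuous spectrum in $I$. Its eigenvalues in $I$ have finite multiplicity and no accumulation point in $I$.
\end{lemma}

\begin{proof}
A compact isometry has finite rank. A non-zero singular continuous measure on $I$ gives mass to a compact null set, by inner regularity. A convergent sequence together with its limit is also a compact null set.
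\end{proof}

Fix $E\in\RR$. Let $A(z)=\sum_nA_n(z-E)^n$ be holomorphic for $|z-E|<\eps$, with values in the bounded operators from $\cK$ to $\cK'$. For $\|M-E\|<\eps$ and bounded $u\colon\cM\to\cK$, put
\[
A\star u=\sum_{n\ge0}A_nu(M-E)^n .
\]
The series converges in norm, and $(AA')\star u=A\star(A'\star u)$. If $M$ is a number $\lambda$, then $A\star u=A(\lambda)u$. In the situation \eqref{Psi} we have $P(\xi,\cdot)\star\Psi=0$.

For a finite non-empty set $Z\subset\RR^\nu$, let $d_Z(y)=\operatorname{dist}(y,Z)$. We shall consider operators $v,v_1,\dots,v_n$ defined on $\cM$ that are built from $Z$, a thin $M$, and a solution $u$ of some equation. We write
\[
v\preceq(v_1,\dots,v_n)
\]
if there are $\eps,C>0$ and holomorphic functions $A_j$ on $|z-E|<\eps$, with $\|A_j(z)\|\le C$, such that $v=\sum_jA_j\star v_j$ whenever $\|M-E\|<\eps$. \emph{The $A_j$ may depend on $Z$, but not on $M$ or $u$. The constants $\eps$ and $C$ do not depend on $M$ or $u$ either, and they depend on $Z$ only through an upper bound for its cardinality.} The relation $\preceq$ is transitive. When $v$ contains an unbounded weight, the boundedness of $v$ is part of the statement.

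\begin{definition}\label{Def-Rellich}
Let $A$ be holomorphic near $E$, with values in the bounded operators on $L^2(\RR^\nu;\cK)$. We say that $A$ has the \emph{Rellich property at $E$} if for all $m\ge1$ and $\delta>0$ there is $\delta'>0$ such that
\[
\e^{\delta'd_Z}u\preceq\e^{\delta d_Z}(A\star u)
\]
for $1\le|Z|\le m$, thin $M$, and all bounded $u\colon\cM\to L^2(\RR^\nu;\cK)$ for which the right-hand side is bounded.
\end{definition}

In other words, $u=L_Z\star(A\star u)$, where $\e^{\delta'd_Z}L_Z(z)\e^{-\delta d_Z}$ is holomorphic on a fixed disc and bounded uniformly in $Z$.

\begin{remark}\label{Rem-Rellich}
One may always decrease $\delta'$, and it suffices to consider small $\delta$. The property passes to products, by applying it to one factor at a time. It passes from $A$ to $1\otimes A$, with $1\otimes L_Z$ in place of $L_Z$, by pairing with vectors in the extra tensor factor. Finally, let $\rho$ be real analytic and real valued near $E$. For $M$ close to $E$, the operator $\rho(M)$ is thin, and $(A\circ\rho)\star u$ computed with $M$ equals $A\star u$ computed with $\rho(M)$. So if $A$ has the property at $\rho(E)$, then $A\circ\rho$ has it at $E$.\remend
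\end{remark}

Let $D=-\ri\nabla$ and $L^2_\delta=\e^{-\delta|y|}L^2$. We use the Paley-Wiener theorem in the following form. If $\hat f$ is holomorphic in $\TT_{2\delta}$, then $\|f\|_{L^2_\delta}\le C\sup_{|b|<2\delta}\|\hat f(\cdot+\ri b)\|_{L^2}$.

\begin{lemma}\label{Lem-Local}
Let $A$ be a bounded holomorphic operator valued function on $\TT_\tau$. For $0\le\delta\le\tau/2$ and every real $1$-Lipschitz function $d$,
\[
\|\e^{\delta d}A(D)\e^{-\delta d}\|\le C_\tau\sup\|A\| .
\]
\end{lemma}

\begin{proof}
For $|b|<\tau$ we have $\e^{b\cdot y}A(D)\e^{-b\cdot y}=A(D+\ri b)$. Hence the block of $A(D)$ between the unit cubes centred at $j,j'\in\mathbb Z^\nu$ has norm at most $C\e^{-\tau|j-j'|}\sup\|A\|$. Now apply Schur's test.
\end{proof}

If $A$ is also holomorphic and uniformly bounded in a parameter $z$, then the weighted operator is holomorphic in $z$. Indeed, it is bounded and has holomorphic matrix elements on a dense set.

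\section{The Helmholtz Equation with Several Centres}\label{Sec-Helm}

In this section $\nu\ge2$ and $E>0$, and we put $p(q,z)=(q^2-z)/(q^2+1)$. Our goal is the following statement.

\begin{proposition}\label{Prop-Helm}
The family $p(z)=p(D,z)$ on $L^2(\RR^\nu)$ has the Rellich property at $E$.
\end{proposition}

This is false for $\nu=1$, as one sees by cutting off a plane wave near two distant points.

\subsection{One Centre}

For $0<\sigma\le1$, let
\[
Q_\sigma=\{\zeta\in\CC^\nu\mid\zeta^2=1,\ |\im\zeta|<\sigma\}.
\]
This is a connected complex manifold. A holomorphic function on it that vanishes on the real sphere $S^{\nu-1}$ vanishes identically. For open $V\subset Q_1$, let $\cA(V)$ be the Hilbert space of holomorphic functions on $V$ that are square integrable with respect to surface measure.

Let $\delta>0$ and $\sigma\le\min\{1,\delta/(4\sqrt E)\}$. For $z$ near $E$ we have $|\im(\sqrt z\zeta)|\le\delta/2$ on $Q_\sigma$. Thus
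\[
(\gamma(z)f)(\zeta)=\hat f(\sqrt z\,\zeta)=(2\pi)^{-\nu/2}\int\e^{-\ri\sqrt z\,\zeta\cdot y}f(y)\,\D y
\]
defines a bounded holomorphic family $\gamma(z)\colon L^2_\delta\to\cA(Q_\sigma)$.

\begin{lemma}\label{Lem-One}
For $\delta$ and $\sigma$ as above, there are $\delta',\eps>0$ and bounded holomorphic families $\cL(z)\colon L^2_\delta\to L^2_{\delta'}$ and $\cE(z)\colon\cA(Q_\sigma)\to L^2_{\delta'}$, $|z-E|<\eps$, such that
\begin{equation}\label{Division}
p(z)\cL(z)+\cE(z)\gamma(z)=1\quad\text{on }L^2_\delta .
\end{equation}
Let $M$ be thin with $\|M-E\|<\eps$, let $u\colon\cM\to L^2$ be bounded, and suppose that $f=p\star u$ is bounded into $L^2_\delta$. Then $\gamma\star f=0$ and $u=\cL\star f$.
\end{lemma}

\begin{proof}
\emph{Step I: Extension.} The manifold $Q_\sigma$ is closed in the convex domain $U=\{|\re\zeta|<3,\ |\im\zeta|<\sigma\}$. By Cartan's theorem \cite[Section~7.4]{Ho2}, every holomorphic function on $Q_\sigma$ extends holomorphically to $U$. Let $U'=\{|\re\zeta|<2,\ |\im\zeta|<\sigma/2\}$. By the open mapping theorem for Fr\'echet spaces, each $\varphi\in\cA(Q_\sigma)$ has an extension bounded by $C\|\varphi\|$ on $U'$. Let $\cE_0\varphi$ be the holomorphic function of least $L^2(U')$ norm that agrees with $\varphi$ on $Q_{\sigma/2}$. The map $\cE_0$ is linear and bounded.

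Put $\Theta_z(q)=2\sqrt z\,q/(q^2+z)$. The map $\Theta_E$ sends $\RR^\nu$ into the closed real unit ball. The first derivatives of $\Theta$ are bounded for $q$ in a thin tube and $z$ near $E$. So for small $\delta'$ and $\eps$, the points $\Theta_z(q)$ with $q\in\TT_{2\delta'}$ and $|z-E|<4\eps$ stay in a compact subset of $U'$. Define
\[
\widehat{\cE(z)\varphi}(q)=\e^{z-q^2}(\cE_0\varphi)(\Theta_z(q)).
\]
By the Paley-Wiener theorem, $\cE$ has the stated mapping properties.

\emph{Step II: Division.} Let $f\in L^2_\delta$ and let $F(\cdot,z)$ be the Fourier transform of $f-\cE(z)\gamma(z)f$. If $q^2=z$, then $\Theta_z(q)=q/\sqrt z\in Q_{\sigma/2}$, and hence $F(q,z)=0$. It follows that $F/p$ is holomorphic in $(q,z)$.

For each $q$, one of the circles $|z'-E|=2\eps$ and $|z'-E|=3\eps$ has distance at least $\eps/2$ from $q^2$. On that circle $1/|p(q,z')|$ is bounded, uniformly in $q$. For $|z-E|<\eps$, Cauchy's formula therefore bounds $|(F/p)(q,z)|$ by a constant times the integral of $|F(q,z')|$ over both circles. So $\widehat{\cL(z)f}=(F/p)(\cdot,z)$ defines a family with the stated properties, and \eqref{Division} holds.

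\emph{Step III: $\gamma\star f=0$.} Put $v=(D^2+1)^{-1}u$, so that $D^2v-vM=f$. Let $I=[E-\eps',E+\eps']$ with $\|M-E\|<\eps'<\eps$. Fix $\eta\in L^2(S^{\nu-1})$ and define a bounded operator $X\colon\cM\to L^2(I)$ by
\[
(X\phi)(\lambda)=\bigl\la\eta,\widehat{v\phi}(\sqrt\lambda\,\cdot)\bigr\ra_{L^2(S^{\nu-1})} .
\]
Let $\gamma_n$ be the Taylor coefficients of $\gamma$ and let $\Phi_n(\phi)=\la\eta,\gamma_nf\phi\ra_{L^2(S^{\nu-1})}$. Then
\[
\lambda X\phi-XM\phi=\sum_n(\lambda-E)^n\Phi_n(\phi).
\]
Subtract from $X$ the bounded operator $\phi\mapsto\sum_n\sum_{j<n}(\lambda-E)^j\Phi_n((M-E)^{n-1-j}\phi)$. The result $X'$ satisfies
\[
\lambda X'\phi-X'M\phi=\Phi(\phi):=\la\eta,(\gamma\star f)\phi\ra_{L^2(S^{\nu-1})},
\]
where the right-hand side does not depend on $\lambda$.

Cover $\sigma(M)$ by disjoint intervals $I_j\subset I$, pick $\lambda_j\in I_j$, and put $\phi_j=\one_{I_j}(M)\phi$. We have $\Phi(\phi_j)=(\lambda-\lambda_j)X'\phi_j-X'(M-\lambda_j)\phi_j$. Taking norms in $L^2(I_j)$ gives $|I_j|^{1/2}|\Phi(\phi_j)|\le2|I_j|\,\|X'\|\,\|\phi_j\|$. Hence
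\[
|\Phi(\phi)|\le2\|X'\|\Bigl(\sum_j|I_j|\Bigr)^{1/2}\|\phi\| .
\]
Since $M$ is thin, $\Phi=0$. Thus $(\gamma\star f)\phi$ vanishes on $S^{\nu-1}$, and therefore on $Q_\sigma$.

\emph{Step IV: Uniqueness.} By \eqref{Division} and Step III, $p\star(u-\cL\star f)=0$. So $v'=(D^2+1)^{-1}(u-\cL\star f)$ satisfies $D^2v'=v'M$. This gives $v'=\one_{\sigma(M)}(D^2)v'=0$.
\end{proof}

\subsection{Splitting Off a Cluster}

The far fields of the different centres cancel. We shall see that the far field of an extreme cluster is then exponentially small by itself, so that the cluster can be split off.

\begin{proof}[Proof of Proposition~\ref{Prop-Helm}]
We use induction on $m$. The case $m=1$ follows from Lemma~\ref{Lem-One} and translation invariance. Let $|Z|=m\ge2$, let $\delta>0$, and fix $\sigma$ as above. Let $f=p\star u$ and $F=\e^{\delta d_Z}f$.

Let $\ell$ be the diameter of $Z$. After a Euclidean motion, $0$ and $(-\ell,0,\dots,0)$ belong to $Z$. Each $x\in Z$ is within distance $\ell$ of both points, so
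\begin{equation}\label{Extreme}
|x|\le\ell\quad\text{and}\quad x_1\le-|x|^2/(2\ell).
\end{equation}

\emph{Step I: Choice of a scale.} Let $\zeta^0=(\ri\sigma/2,\sqrt{1+\sigma^2/4},0,\dots,0)\in Q_\sigma$. For $t\in(0,1]$ put $\kappa(t)=\sqrt E\,\sigma t^2/8$. Choose a neighborhood $V_t\subset Q_\sigma$ of $\zeta^0$ and a disc around $E$ on which $|\sqrt z\zeta-\sqrt E\zeta^0|\le\kappa(t)$. For such $\zeta$ and $z$, \eqref{Extreme} gives
\begin{equation}\label{Damping}
\im(\sqrt z\zeta)\cdot x\le-\kappa(t)\ell\qquad\text{if }x\in Z\text{ and }|x|\ge t\ell .
\end{equation}

Since $Q_\sigma$ is connected and $Q_{\sigma/2}$ is relatively compact in it, Hadamard's three circles theorem, applied along finitely many chains of coordinate balls, gives $\theta_t\in(0,1)$ and $C_t$ such that
\[
\|\varphi\|_{\cA(Q_{\sigma/2})}\le C_t\|\varphi\|_{\cA(V_t)}^{\theta_t}\|\varphi\|_{\cA(Q_\sigma)}^{1-\theta_t}.
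\]
With $b(t)=\theta_t\kappa(t)/2$, this implies
\begin{equation}\label{Interp}
\e^{b(t)\ell}\|\varphi\|_{\cA(Q_{\sigma/2})}\le C_t\bigl(\e^{\kappa(t)\ell}\|\varphi\|_{\cA(V_t)}+\e^{-b(t)\ell}\|\varphi\|_{\cA(Q_\sigma)}\bigr).
\end{equation}

Define $t_1=1$ and $t_{i+1}=\min\{t_i/2,b(t_i)/\delta\}$. One of the intervals $(t_{i+1}\ell,t_i\ell)$, $i=1,\dots,m$, contains no $|x|$ with $x\in Z$. Fix such an $i$ and write $\kappa,b,V$ for $\kappa(t_i),b(t_i),V_{t_i}$. These range over a finite list that does not depend on $Z$. The sets
\[
Z_1=\{x\in Z\mid|x|\le t_{i+1}\ell\},\qquad Z_2=\{x\in Z\mid|x|\ge t_i\ell\}
\]
are non-empty and partition $Z$.

\emph{Step II: The far field of $Z_1$.} Put $f_1=\one_{d_{Z_1}\le d_{Z_2}}f$ and $f_2=f-f_1$, so that $\e^{\delta d_{Z_j}}f_j\preceq F$. By Lemma~\ref{Lem-One},
\[
\varphi:=\gamma\star f_1=-\gamma\star f_2 .
\]
Since $\delta|y|\le\delta d_{Z_1}(y)+b\ell$, the first expression gives $\e^{-b\ell}\varphi\preceq F$. By \eqref{Damping}, we have $|\e^{-\ri\sqrt z\zeta\cdot y}|\le\e^{-\kappa\ell}\e^{\delta d_{Z_2}(y)/2}$ for $\zeta\in V$. As $\|\e^{-\delta d_{Z_2}/2}\|_{L^2}$ is bounded in terms of $m$ and $\delta$, the second expression gives $\e^{\kappa\ell}\varphi|_V\preceq F$.

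An inequality $\|Av\|\le C(\|A_1v\|+\|A_2v\|)$ between Hilbert space operators implies $A=X_1A_1+X_2A_2$ with $\|X_j\|\le\sqrt2C$, cf.\ \cite{Do}. We apply this to the three restriction maps in \eqref{Interp} and obtain
\[
\e^{b\ell}\varphi|_{Q_{\sigma/2}}\preceq F .
\]

\emph{Step III: Splitting the solution.} Take $\cL$ and $\cE$ from Lemma~\ref{Lem-One} with $\sigma/2$ in place of $\sigma$, and call the resulting decay rate $\delta_1$. Let $h=\cE\star(\varphi|_{Q_{\sigma/2}})$. Then $\e^{b\ell+\delta_1|y|}h\preceq F$. Since $d_{Z_j}(y)\le|y|+\ell$, we get $\e^{\delta_2d_{Z_j}}h\preceq F$ for $j=1,2$, where $\delta_2=\min\{\delta,\delta_1,b\}$.

The operators $u_1=\cL\star f_1$ and $u_2=u-u_1$ are bounded. By \eqref{Division},
\[
p\star u_1=f_1-h,\qquad p\star u_2=f_2+h .
\]
The induction hypothesis, with rate $\delta_2$, gives $\e^{\delta'd_{Z_j}}u_j\preceq F$ for some $\delta'>0$. Since $d_Z\le d_{Z_j}$, we conclude that $\e^{\delta'd_Z}u\preceq F$.
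\end{proof}

\section{The Induction over the Energy}\label{Sec-Pol}

In this section we assume Condition~\ref{Cond-P} and prove Theorems~\ref{Thm-thr}--\ref{Thm-sc}. Note that $s_\Omega>0$, by (S4). The set $\cC$ is closed and contained in $[\Sigma_0,\infty)$, so $\cT$ is closed too. We also have
\begin{equation}\label{Shift}
E\notin\cT\iff E-1\notin\cC\cup\cT .
\end{equation}
A regular energy is an eigenvalue of $H(q)$ only for a null set of $q$. It is therefore not an eigenvalue of $H$.

\subsection{Removing a Phonon}

We realize the full Hamiltonian as $H=H(D)$ on $\cH=L^2(\RR^\nu_y;\cF)$, where $y$ is the particle position. We abbreviate $R=R(D)$, $P(z)=P(D,z)$ and $\cH_\delta=L^2_\delta(\RR^\nu;\cF)$.

We identify $L^2(\RR^\nu_k;\cF)$ with a copy of $\cH$ through $v\mapsto(2\pi)^{-\nu/2}\int\e^{-\ri k\cdot s}v(k)\,\D k$. In this copy the variable is called $s$, and $k=-D_s$. For an operator $A$ on $\cH$, let $A^q=\e^{-\ri q\cdot s}A\e^{\ri q\cdot s}$. Then \eqref{PT} reads
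\begin{equation}\label{PTq}
P(z-1)^qB(q)=B'(q)P(q,z)-G(q).
\end{equation}
We write $\beta$ for multiplication by $\beta(k)$, and put $G_0=\beta^{-1}G$. The function $k\mapsto g_0(k)R(q-k)R(q)\psi$ is holomorphic in a tube. By (P3), \eqref{ResBounds} and the Paley-Wiener theorem, there is $\mu>0$ such that
\begin{equation}\label{G0}
G_0(q)\colon\cF\to\cH_\mu\quad\text{is bounded and holomorphic for $q$ in a tube.}
\end{equation}

The multipliers $B(D)$, $B'(D)$ and $G(D)$ map $\cH$ into $\cH^{(1)}=L^2(\RR^\nu_y;\cH)$, whose elements are $\cF$-valued functions of $(y,s)$. The position of the removed phonon is
\[
x=y-s .
\]
An operator $A$ on $\cH$ acts on $\cH^{(1)}$ in two ways. We write $A_y$ for its action in $y$ at fixed $x$, and $A_s$ for its action in $s$ at fixed $x$. We record three facts.
\begin{itemize}
\item[(a)] $A_y=A_s$ if $A$ commutes with translations.
\item[(b)] Functions of $x$ commute with $A_y$ and $A_s$. Since $k=D_x$ at fixed $y$, functions of $k$ commute with $A_y$.
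\item[(c)] On $L^2(\RR^\nu_y;\cH)$, the operator $A_s$ is the multiplier with symbol $q\mapsto A^q$. Indeed, at fixed $s$, the Fourier transform in $x$ is $\e^{\ri q\cdot s}$ times the Fourier transform in $y$.
\end{itemize}
With $P^{(1)}(z)=P(z-1)_y=P(z-1)_s$, we get from \eqref{PTq} that
\begin{equation}\label{PTD}
P^{(1)}(z)B(D)=B'(D)P(z)-G(D).
\end{equation}

Our first application says that a state of sharp energy cannot keep the particle in a bounded region.

\begin{lemma}\label{Lem-Soft}
If $E\notin\cC\cup\cT$, then $\lim_{t\downarrow0}\|\one_{[E-t,E+t]}(H)\la y\ra^{-1}\|=0$. Consequently, for each $\eta>0$ there is $C_\eta$ such that
\begin{equation}\label{Soft}
\|\la y\ra^{-1}u\|\le\eta\|u\|+C_\eta\|P(E)u\|,\qquad\|u\|\le\eta\|\la y\ra u\|+C_\eta\|P(E)u\| .
\end{equation}
These bounds also hold in the tensor product of $\cH$ with any Hilbert space.
\end{lemma}

\begin{proof}
The bounds follow from the first claim by splitting $u$ with the spectral projection. The first claim is trivial for $E<\Sigma_0$. By induction we may assume it at $E-1$.

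Let $u_n$ be a bounded sequence with $P(E)u_n\to0$. We must show that $\la y\ra^{-1}u_n\to0$. Since $E$ is not an eigenvalue of $H$, the sequence tends weakly to zero. Moreover $u_n-(E+c)Ru_n\to0$. So it suffices to prove that $\la y\ra^{-1}Ru_n$ is precompact.

Put $W_n=B(D)u_n$ and view $\cH^{(1)}$ as $L^2(\RR^\nu_x)\otimes\cH$, in the variables $(x,y)$. We claim that $\la y\ra^{-1}W_n$ is tight. Let $\chi_\rho(y)=\e^{-y^2/\rho^2}$. Since $R(q)$ is Lipschitz in $q$, we have $\|[R,\chi_\rho]\|\le C/\rho$. Also $\la y\ra^{-1}(1-\chi_\rho)\le1/\rho$. Apply the first bound in \eqref{Soft}, at $E-1$, to $\chi_\rho\bar\pi W_n$. Using \eqref{PTD}, we obtain
\begin{equation}\label{SoftStep}
\limsup_n\|\bar\pi\la y\ra^{-1}W_n\|\le C\eta+C'_\eta\bigl(\rho^{-1}+\|\bar\pi\chi_\rho G(D)\|\bigr).
\end{equation}
For fixed $\rho$, the last norm can be made small by a choice of $\pi$ with finite rank. Indeed, by \eqref{ResBounds} we may replace the explicit factor $g$ in $G$ by a square integrable function $g_1$, with a small error in norm. Then $G(D)$ becomes $R_y\,\check g_1(x-y)R$, where $\check g_1$ is the inverse Fourier transform. The operator $\chi_\rho R\la y\ra$ is bounded, and the functions $\la y\ra^{-1}\check g_1(\cdot-y)$, $y\in\RR^\nu$, form a precompact subset of $L^2(\RR^\nu_x)$. Choosing first $\eta$, then $\rho$ and then $\pi$ in \eqref{SoftStep} proves the claim.

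Finally we undo the Lee-Low-Pines transformation and put $v_n(y)=\e^{-\ri y\cdot\Pf}(Ru_n)(y)$. By \eqref{ResBounds}, the sequences $w(D)v_n$ and $N^{1/2}v_n$ are bounded. If $\check a(x)$ denotes the annihilation operator in position space, then
\[
\check a(x)v_n(y)=\e^{-\ri y\cdot\Pf}\check a(x-y)(Ru_n)(y)=\e^{-\ri y\cdot\Pf}W_n(x,y).
\]
By the claim and \eqref{Trunc}, the sequence $\la y\ra^{-1}v_n$ is uniformly approximated by sequences $\la y\ra^{-1}\Gamma(\pi)\one_{N\le j}v_n$ with $\pi$ of finite rank. These are precompact, because $\la y\ra^{-1}w(D)^{-1}$ is compact on $L^2(\RR^\nu)$.
\end{proof}

\subsection{An Analytic Fredholm Family}\label{Sec-Fred}

In this subsection we assume that $E\notin\cT$ and that $P$ has the Rellich property at $E-1$. Fix any $\delta_2\in(0,\mu/2]$. Definition~\ref{Def-Rellich}, with $Z=\{0\}$, provides $\delta_3>0$ and a bounded holomorphic family $L(z)\colon\cH_{\delta_2}\to\cH_{\delta_3}$, for $z$ near $E$, such that
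\begin{equation}\label{LeftInv}
u=L\star f\quad\text{whenever $f=P(\cdot-1)\star u$ is bounded into $\cH_{\delta_2}$.}
\end{equation}
Here $u$ is bounded, and $M$ is thin and close to $E$. Define
\begin{equation}\label{DefT}
T(q,z)=\begin{pmatrix}P(q,z)\\B(q)+\beta L(z)^qG_0(q)\end{pmatrix}\colon\cF\to\cF\oplus\cH .
\end{equation}
Write $\beta=\beta_2+\beta_\infty$ with $\beta_2\in L^2$ and $\beta_\infty\in L^\infty$. For every $\delta>0$, the operator $\beta_2(k)\e^{-\delta|s|}$ is Hilbert-Schmidt on $\hh$, so $\beta$ is bounded from $\cH_\delta$ to $\cH$. For small $\im q$, the factors $\e^{\pm\ri q\cdot s}$ in $L(z)^q$ are absorbed by the weights in \eqref{G0} and in $\cH_{\delta_3}$. Hence $T$ is bounded and holomorphic on the product of a tube and a disc around $E$.

\begin{lemma}\label{Lem-T} The family $T$ has the following properties.
\begin{enumerate}
\item[\textup{(i)}] Let $\xi\in\RR^\nu$ and let $\Psi$ be as in \eqref{Psi}, with $K$ in a small interval around $E$ that does not depend on $\xi$. Then $T(\xi,\cdot)\star\Psi=0$. In particular, $\ker T(\xi,\lambda)=\ker(H(\xi)-\lambda)$ for real $\lambda$ near $E$.
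\item[\textup{(ii)}] Let $q_n\in\RR^\nu$, $\|\psi_n\|=1$ and $T(q_n,E)\psi_n\to0$. Then $\{q_n\}$ is bounded and $\{\psi_n\}$ is precompact.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $P(\xi,\cdot)\star\Psi=0$. The bounded operator $\beta^{-1}$ commutes with $P(z-1)^\xi$. By \eqref{PTq}, the operator $u=\e^{\ri\xi\cdot s}\beta^{-1}B(\xi)\Psi$ therefore solves
\[
P(\cdot-1)\star u=-\e^{\ri\xi\cdot s}G_0(\xi)\Psi .
\]
Now \eqref{LeftInv} says that the second component of $T(\xi,\cdot)\star\Psi$ vanishes. For the last statement take $K=\{\lambda\}$.

(ii) The sequence $V_n=-L(E)^{q_n}G_0(q_n)\psi_n$ is bounded in $\cH_{\delta_3}$, and $B(q_n)\psi_n-\beta V_n\to0$. Multiplying \eqref{PTq} by $\beta^{-1}$, we find that
\[
P(E-1)^{q_n}V_n+G_0(q_n)\psi_n\to0 .
\]
Let $\chi\in C_0^\infty(\RR^\nu)$ equal one near the origin, and put $\chi_\Lambda=\chi(k/\Lambda)$. This operator commutes with $P(E-1)^{q_n}$, and $\la s\ra\chi_\Lambda\la s\ra^{-1}$ is bounded uniformly in $\Lambda\ge1$. By \eqref{Shift}, we may use the second bound in \eqref{Soft} at $E-1$. Applied to $\e^{\ri q_n\cdot s}(1-\chi_\Lambda)V_n$, it gives
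\[
\limsup_n\|(1-\chi_\Lambda)V_n\|\le C\eta+CC_\eta\|(1-\chi_\Lambda)g_0/w\| .
\]
The right-hand side is small if we choose first $\eta$ and then $\Lambda$. Since $\chi_\Lambda\e^{-\delta_3|s|}$ is compact on $\hh$, the sequence $V_n$ is tight. Hence $\beta_\infty V_n$ is tight. So is $\beta_2V_n$, because $\beta_2(k)\e^{-\delta_3|s|}$ is compact.

Thus $\ba R(q_n)\psi_n=B(q_n)\psi_n$ is tight, and $R(q_n)\psi_n$ is precompact by Lemma~\ref{Lem-Tight}. Since $\psi_n-(E+c)R(q_n)\psi_n\to0$, the sequence $\psi_n$ is precompact as well. By \eqref{ResBounds}, $R(q)\to0$ strongly as $|q|\to\infty$. A subsequence with $|q_n|\to\infty$ would thus have $\psi_n\to0$, which is impossible.
\end{proof}

Put $\cN(q,z)=T(\bar q,\bar z)^*T(q,z)$. This family is bounded and holomorphic, and non-negative for real arguments. By Lemma~\ref{Lem-T}~(ii), zero is not in the essential spectrum of $\cN(q,E)$ for any real $q$, and $\cN(q,E)$ has a uniform positive lower bound for large $|q|$. By Cauchy's estimates, we can shrink the tube and the disc and find $r_*$ such that
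\begin{equation}\label{LargeQ}
\|\cN(q,z)^{-1}\|\le C\qquad\text{for }|\re q|\ge r_* .
\end{equation}

Given $q_0\in\RR^\nu$, let $\Pi$ be the orthogonal projection onto $\ker\cN(q_0,E)=\ker(H(q_0)-E)$. It has finite rank. With $\bar\Pi=1-\Pi$, the operator $\bar\Pi\cN\bar\Pi$ is invertible on $\Ran\bar\Pi$ near $(q_0,E)$. There we can form the holomorphic Feshbach matrix
\[
\sF=\Pi\cN\Pi-\Pi\cN\bar\Pi(\bar\Pi\cN\bar\Pi)^{-1}\bar\Pi\cN\Pi\qquad\text{on }\Ran\Pi .
\]
Up to invertible holomorphic factors, $\cN$ equals $\sF\oplus\bar\Pi\cN\bar\Pi$. For real $(q,\lambda)$ near $(q_0,E)$ we thus have
\begin{equation}\label{Feshbach}
\dim\ker\sF(q,\lambda)=\dim\ker(H(q)-\lambda),\qquad
\la\varphi,\sF(q,\lambda)\varphi\ra=\min_{\Pi\psi=\varphi}\|T(q,\lambda)\psi\|^2 .
\end{equation}

\begin{lemma}\label{Lem-S}
Suppose in addition that $E$ is regular, with $r_1,\dots,r_n$ as in Definition~\ref{Def-Reg}. Let
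\[
\Delta(q,z)=\prod_{j=1}^np\bigl(q,r_j(z)^2\bigr)^2 .
\]
There is a bounded holomorphic family $S$, on the product of a tube and a disc around $E$, such that $S(q,z)T(q,z)=\Delta(q,z)\one_\cF$.
\end{lemma}

\begin{proof}
We take $S(q,z)=\Delta(q,z)\cN(q,z)^{-1}T(\bar q,\bar z)^*$. By \eqref{LargeQ} and compactness, it suffices to show that $\Delta\cN^{-1}$ extends holomorphically to a neighborhood of each point $(q_0,E)$ with $q_0$ real. If $|q_0|\ne r_j(E)$ for all $j$, then $\cN(q_0,E)$ is invertible and there is nothing to prove.

Let $|q_0|=r_j(E)$, and let $\lambda(q)=r_j^{-1}(|q|)$ be the mass shell, continued analytically near $q_0$. The multiplicity along the shell equals the rank of $\Pi$. So $\sF(q,\lambda(q))=0$ for real $q$, by \eqref{Feshbach}. Since $\sF\ge0$ for real arguments, $\partial_z\sF(q,\lambda(q))=0$ as well. Both identities persist for complex $q$. Hence
\[
\sF(q,z)=(z-\lambda(q))^2\,\sF_1(q,z)
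\]
with $\sF_1$ holomorphic. For real $t$ we have
\[
\|T(q_0,E+t)\psi\|\ge\|\Pi P(q_0,E+t)\psi\|=\frac{|t|}{E+c}\|\Pi\psi\| .
\]
By \eqref{Feshbach}, $\sF_1(q_0,E)\ge(E+c)^{-2}$. Therefore $(z-\lambda(q))^2\cN^{-1}$ extends holomorphically to a neighborhood of $(q_0,E)$. Finally, $q^2-r_j(z)^2$ vanishes for $z=\lambda(q)$, so $\Delta$ is divisible by $(z-\lambda(q))^2$.
\end{proof}

\subsection{The Rellich Property of the Polaron}

\begin{proposition}\label{Prop-Main}
If $E\notin\cC\cup\cT$, then $P$ has the Rellich property at $E$.
\end{proposition}

\begin{proof}
If $E<\Sigma_0$, then $P(q,z)^{-1}$ is bounded and holomorphic for $q$ in a tube and $z$ near $E$. The claim then follows from Lemma~\ref{Lem-Local}. By induction and \eqref{Shift}, we may assume that $P$ has the Rellich property at $E-1$.

Fix $m$, and let $\delta\le\mu/2$ be so small that Lemma~\ref{Lem-Local} applies to $R$ and $B'$. Let $1\le|Z|\le m$, let $u\colon\cM\to\cH$ be bounded, and suppose that $\e^{\delta d_Z}f$ is bounded, where $f=P\star u$. We abbreviate
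\[
\bu=(u,\e^{\delta d_Z}f).
\]
On $\cH^{(1)}$ we write $d_x=d_Z(x)$ and $d_y=d_Z(y)$. Note that $|d_x-d_y|\le|s|$.

\emph{Step I: One more centre.} Put
\[
W=\beta^{-1}B(D)u,\qquad F_1=B'(D)f,\qquad F_2=-G_0(D)u .
\]
By \eqref{PTD} and (b),
\begin{equation}\label{EqW}
P^{(1)}\star W=\beta^{-1}F_1+F_2 .
\end{equation}
Lemma~\ref{Lem-Local} gives $\e^{\delta d_y}F_1\preceq\bu$, and by (b) the same holds for $\beta^{-1}F_1$. From \eqref{G0} we get $\e^{\delta|s|}F_2\preceq\bu$.

Restrict $x$ in \eqref{EqW} to the unit cube centred at $j\in\mathbb Z^\nu$. There $d_{Z\cup\{j\}}(y)$ differs from $\min\{d_y,|s|\}$ by at most $\sqrt\nu$. Apply the Rellich property at $E-1$ to the set $Z\cup\{j\}$, which has at most $m+1$ points, with the $L^2$ space of the cube as an extra tensor factor. The disc and the bounds do not depend on $j$, so we may take the direct sum over all cubes. This gives $\delta_1\in(0,\delta]$ such that
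\begin{equation}\label{MinWeight}
\e^{\delta_1\min\{d_y,|s|\}}W\preceq\bu .
\end{equation}

\emph{Step II: Separating the new centre from the old ones.} Let $W'=\one_{|s|\le d_y}W$ and $W''=W-W'$. By \eqref{MinWeight}, $\e^{\delta_1|s|}W'\preceq\bu$ and $\e^{\delta_1d_y}W''\preceq\bu$. By \eqref{EqW},
\begin{equation}\label{F3}
F_3:=P^{(1)}\star W'-F_2=\beta^{-1}F_1-P^{(1)}\star W'' .
\end{equation}
We apply Lemma~\ref{Lem-Local} at fixed $x$. The first expression for $F_3$ gives $\e^{\delta_1|s|}F_3\preceq\bu$, and the second gives $\e^{\delta_1d_y}F_3\preceq\bu$. Hence $\e^{\delta_1\max\{d_y,|s|\}}F_3\preceq\bu$. With $\delta_2=\delta_1/3$, it follows that
\begin{equation}\label{F3Bounds}
\e^{\delta_2(d_x+|s|)}F_3\preceq\bu,\qquad\e^{\delta_2(d_x+d_y)}F_3\preceq\bu .
\end{equation}

We now use the Rellich property at $E-1$ with rate $\delta_2$, for the sets $\{0\}$ and $Z$. Denote the corresponding left inverses of $P(z-1)$ by $L(z)$ and $\tilde L(z)$, and let $\delta_3\le\delta_2/2$ be a decay rate for both. Note that $L$ does not depend on $Z$. From \eqref{F3} and (a) we obtain
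\[
W'=L_s\star(F_2+F_3),\qquad W''=\tilde L_y\star(\beta^{-1}F_1-F_3).
\]
Put $F_4=L_s\star F_3-\tilde L_y\star F_3$. Both $L_s$ and $\tilde L_y$ commute with functions of $x$, and $\delta_3(d_x+d_y)\le\delta_2d_x+\delta_3|s|$. So \eqref{F3Bounds} implies
\begin{equation}\label{F4}
\e^{\delta_3(d_x+d_y)}F_4\preceq\bu .
\end{equation}
Add the formulas for $W'$ and $W''$ and multiply by $\beta$. Since $\beta^{-1}$ commutes with $\tilde L_y$, we arrive at
\begin{equation}\label{Key}
B(D)u-\beta L_s\star F_2=\tilde L_y\star F_1+\beta F_4 .
\end{equation}

Define $T$ by \eqref{DefT}, with this $L$. By (c), the left-hand side of \eqref{Key} is the second component of $T(D,\cdot)\star u$. The first component is $f$. On the right-hand side we use \eqref{F4} and
\[
\|\beta(D_x)\e^{-\delta_3d_x}\|\le\|\beta_\infty\|_{L^\infty}+\|\beta_2\|_{L^2}\|\e^{-\delta_3d_Z}\|_{L^2},
\]
which is bounded uniformly for $|Z|\le m$. We conclude that
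\begin{equation}\label{TLocal}
\e^{\delta_3d_y}\,T(D,\cdot)\star u\preceq\bu .
\end{equation}

\emph{Step III: Reduction to the Helmholtz equation.} Apply $S(D,\cdot)$ from Lemma~\ref{Lem-S} to $T(D,\cdot)\star u$. By \eqref{TLocal} and Lemma~\ref{Lem-Local}, $\e^{\delta_4d_Z}\Delta(D,\cdot)\star u\preceq\bu$ for some $\delta_4>0$. By Proposition~\ref{Prop-Helm} and Remark~\ref{Rem-Rellich}, the family $\Delta(D,\cdot)$ has the Rellich property at $E$. Hence there is $\delta'>0$ such that
\[
v:=\e^{\delta'd_Z}u=A_1\star u+A_2\star(\e^{\delta d_Z}f),
\]
where $A_1$ and $A_2$ are holomorphic on a fixed disc and bounded uniformly in $Z$.

\emph{Step IV: Removing $u$ from the right-hand side.} Let $I=[E-t,E+t]$ and $Y=\one_{\RR\setminus I}(H)(H+c)(H-E)^{-1}$. Then $u=\one_I(H)u+YP(E)u$. Since $P(E)=P(z)+(z-E)R$, we get
\[
v=A_3\star v+(A_1Y)\star f+A_2\star(\e^{\delta d_Z}f),\qquad
A_3(z)=A_1(z)\bigl(\one_I(H)+(z-E)YR\bigr)\e^{-\delta'd_Z}.
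\]
By translation invariance, $\|\one_I(H)\e^{-\delta'd_Z}\|\le m\|\one_I(H)\e^{-\delta'|y|}\|$. By Lemma~\ref{Lem-Soft}, this tends to zero with $t$. We choose first $t$ and then the disc so that $\|A_3(z)\|\le1/2$ for all $Z$. Applying $(1-A_3)^{-1}$ gives $v\preceq\e^{\delta d_Z}f$.
\end{proof}

By Proposition~\ref{Prop-Main} and \eqref{Shift}, the constructions of Subsection~\ref{Sec-Fred} are available at every $E\notin\cT$.

\begin{proof}[Proof of Theorem~\ref{Thm-thr}]
Let $E\notin\cT$. We show that all $\lambda\ne E$ near $E$ are regular. By (P2) it suffices to consider momenta $q=(t,0,\dots,0)$, and we write $\cN(t,z)$ and $\sF(t,z)$.

By \eqref{LargeQ} and the analytic Fredholm theorem, $\cN(t,E)$ is invertible for all but finitely many real $t$. For $\lambda$ near $E$, the operator $\cN(t,\lambda)$ is invertible for all real $t$ outside small neighborhoods of these points. Near each of them, $\det\sF(\cdot,E)$ does not vanish identically. Apply the Weierstrass preparation theorem and Puiseux's theorem. They give an integer $l\ge1$ such that, for either sign, the nearby zeros of $\det\sF(\cdot,E\pm\tau^l)$ are given by finitely many functions $t_i(\tau)$ that are holomorphic near $\tau=0$.

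Consider the following real analytic functions of real $\tau$:
\[
\im t_i,\qquad t_i,\qquad t_i-t_j,\qquad t_i',\qquad\text{the minors of }\sF(t_i(\tau),E\pm\tau^l).
\]
Each of them either vanishes identically or has no small positive zero. A real branch $t_i$ cannot be constant, since a single fiber Hamiltonian would then have uncountably many eigenvalues. So for small $\tau>0$ the distinct real branches are disjoint and non-zero, they have non-zero derivatives, and the rank of $\sF$ is constant along each. By \eqref{Feshbach}, the positive branches, as functions of $\lambda=E\pm\tau^l$, satisfy Definition~\ref{Def-Reg}.

Thus $\cC$ accumulates only at $\cT$, and in particular $\cC\setminus\cT$ is countable. If $\cC$ is countable below $\Sigma_0+n$, then $\cT$, and hence $\cC$, is countable below $\Sigma_0+n+1$. Since $\cC$ is empty below $\Sigma_0$, both sets are countable. We have already seen that they are closed.
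\end{proof}

\begin{proof}[Proof of Theorems~\ref{Thm-pp} and~\ref{Thm-sc}]
Let $E\notin\cT$ and $\xi\in\RR^\nu$. Let $\Pi$ be the finite rank projection onto $\ker\cN(\xi,E)$. Then $\cN(\xi,z)+\Pi$ is invertible for $z$ near $E$. Take $\Psi$ as in \eqref{Psi}, with $K$ in a small interval around $E$. Lemma~\ref{Lem-T}~(i) gives $\cN(\xi,\cdot)\star\Psi=0$, so
\[
\Psi=\bigl((\cN(\xi,\cdot)+\Pi)^{-1}\Pi\bigr)\star\Psi .
\]
The right-hand side is a norm convergent series of finite rank operators. Hence $\Psi$ is compact, and Lemma~\ref{Lem-Crit} proves Theorem~\ref{Thm-pp}. The same lemma shows that the singular continuous spectral measures of $H(\xi)$ are carried by $\cT$. They vanish, since $\cT$ is countable.

Finally, let $E\notin\cC\cup\cT$ and let $K$ be a compact null set close to $E$. The inclusion $u$ of $\cM=\Ran\one_K(H)$ into $\cH$ satisfies $P\star u=0$, with $M=H|_\cM$. Proposition~\ref{Prop-Main} gives $u=0$. So the singular spectrum of $H$ lies in the countable set $\cC\cup\cT$.
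\end{proof}

\section{General Dispersion Relations}\label{Sec-Gen}

In this section we assume only Condition~\ref{Cond-S} and prove Theorem~\ref{Thm-gen}. We again show that $\ba\Psi$ is tight on the unit ball. The part with energy away from $\sigma(M)$ is handled by a contour integral, and the remaining part by a trace estimate.

\subsection{The Off-shell Part}

Let $q\in\RR^\nu$, and let $K$ be a compact subset of a compact interval $I$. Here $K$ need not be a null set. Define $M$ and $\Psi$ by \eqref{Psi}, with $q$ in place of $\xi$, and put $X=\ba\Psi=B(q)\Psi(M+c)$. Apply \eqref{PT}, with $z=-c$, to $\Psi(M+c)\phi$. It shows that for each $\phi\in\cM$ and almost every $k$, the vector $(X\phi)(k)$ lies in the domain of $H(q-k)$ and
\begin{equation}\label{Sylvester}
H^{(1)}(q;k)(X\phi)(k)-(XM\phi)(k)=-g(k)\Psi\phi .
\end{equation}

\begin{lemma}\label{Lem-Off}
Let $\vartheta\colon\RR\to[0,1]$ be continuous, zero within distance $\eta>0$ of $I$, and equal to one outside a bounded set. Then
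\[
\vartheta(H^{(1)}(q;k))(X\phi)(k)=Y(k)\phi,\qquad\|Y(k)\|\le C|g(k)|/w(k),
\]
where $C$ depends only on $\eta$ and $\max_{\lambda\in I}|\lambda|$. The set $\{Y(\cdot)\phi\mid\|\phi\|\le1\}$ is tight.
\end{lemma}

\begin{proof}
Write $h=H^{(1)}(q;k)$. Consider the circle that is centred at the midpoint of $I$ and has distance $\eta/2$ from $I$. Apply \eqref{Sylvester} to $(z-M)^{-1}\phi$, multiply by $\vartheta(h)(h-z)^{-1}$, and integrate over this circle. This gives the formula, with
\[
Y(k)=-\frac{g(k)}{2\pi\ri}\oint\vartheta(h)(h-z)^{-1}\Psi(z-M)^{-1}\,\D z .
\]
Since $0<H(q-k)+c\le h+c$, the operator $\vartheta(h)(h-z)^{-1}(H(q-k)+c)$ is uniformly bounded. Moreover $R(q-k)\Psi=R(q-k)R(q)\Psi(M+c)$, so the bound follows from \eqref{ResBounds}. The contour integral is norm continuous in $k$. Hence $Y$ is an $L^2$ limit, in operator norm, of simple functions. This implies tightness.
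\end{proof}

From now on we fix $\xi$ and write $h(k)=H^{(1)}(\xi;k)$. For $g\in L^2$ the next lemma is essentially contained in \cite{M2,MR}.

\begin{lemma}\label{Lem-HVZ}
The spectrum of $h(k)$ below $\Sigma_0^{(2)}(\xi)$ is discrete. For $E<\Sigma_0^{(2)}(\xi)$, the set of $k$ with $\inf\sigma(h(k))\le E$ is bounded.
\end{lemma}

\begin{proof}
Let $K=I=[-c,\lambda]$ with $\lambda<\Sigma_0^{(1)}(q)$. In Lemma~\ref{Lem-Off} we can take $\vartheta=1$ on $[\Sigma_0^{(1)}(q),\infty)$, so that $\vartheta(H^{(1)}(q;k))=1$. By Lemma~\ref{Lem-Tight}, $\Psi$ is compact. So the spectrum of $H(q)$ below $\Sigma_0^{(1)}(q)$ is discrete. The first claim now follows from
\begin{equation}\label{Gap}
\Sigma_0^{(1)}(\xi-k)+\omega(k)\ge\Sigma_0^{(2)}(\xi).
\end{equation}

The second claim is clear if $\omega(k)\to\infty$, so let $s_\Omega>0$. Suppose that $|k_j|\to\infty$ and $\inf\sigma(h(k_j))\le E$, and put $q_j=\xi-k_j$. The energies $\Sigma_0(q_j)$ are bounded. By \eqref{Gap}, they lie at least $\Sigma_0^{(2)}(\xi)-E$ below $\Sigma_0^{(1)}(q_j)$. So there are normalized ground states $\psi_j$, and Lemma~\ref{Lem-Off} gives $\|a(k)\psi_j\|\le C|g(k)|/w(k)$ uniformly in $j$.

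By \eqref{Trunc}, there are $\Lambda$ and $n$ such that $\|\Gamma(\one_{|k|\le\Lambda})\one_{N\le n}\psi_j\|\ge1/2$ for all $j$. On the range of this projection we have $|\Pf|\le n\Lambda$. Hence $\|w_{q_j}\psi_j\|\to\infty$, which contradicts the bound on the energies.
\end{proof}

\subsection{Structure of the Threshold Set}

Let $E<\Sigma_0^{(2)}(\xi)$ be an eigenvalue of $h(k_0)$ of multiplicity $n$. For $k$ near $k_0$, let $\Pi(k)$ be the Riesz projection of $h(k)$ for a small circle around $E$. Let $U_0$ be an isometry from $\CC^n$ onto $\Ran\Pi(k_0)$, and put
\begin{equation}\label{Matrix}
U(k)=\Pi(k)U_0(U_0^*\Pi(k)U_0)^{-1/2},\qquad\sh(k)=U(k)^*h(k)U(k).
\end{equation}
Then $U(k)$ is an isometry onto $\Ran\Pi(k)$, and both $U$ and the Hermitian matrix $\sh$ are real analytic. If $v$ is an eigenvector of $\sh(k)$, the Feynman-Hellmann formula gives $\la v,\nabla\sh(k)v\ra=\la U(k)v,\nabla h(k)U(k)v\ra$.

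It follows that, for $(k,\lambda)$ near $(k_0,E)$, condition \eqref{ZeroVel} can be met at momentum $k$ and energy $\lambda$ if and only if there is an $n\times n$ matrix $V$ with
\begin{equation}\label{Analytic}
\Tr V^*V=1,\qquad(\sh(k)-\lambda)V=0,\qquad\Tr V^*\nabla\sh(k)V=0 .
\end{equation}
Indeed, take for $V$ a multiple of the square root of $U^*\bigl(\sum_j|\psi_j\ra\la\psi_j|\bigr)U$. Conversely, use the non-zero columns of $UV$.

\begin{proof}[Proof of Theorem~\ref{Thm-gen}~\textup{(i)}]
For $\mathrm{Exc}(\xi)$ this follows from Lemma~\ref{Lem-HVZ}. Suppose that $E_j\in\cT^{(1)}(\xi)\setminus\{E\}$ converge to $E<\Sigma_0^{(2)}(\xi)$. By Lemma~\ref{Lem-HVZ}, we may assume that the associated momenta converge to some $k_0$. Then $E$ is an eigenvalue of $h(k_0)$. We may also assume that the matrices in \eqref{Analytic} converge to some $V_0$.

The solutions $(k,\lambda,V)$ of \eqref{Analytic} with $\lambda\ne E$ form a semi-analytic set whose closure contains $(k_0,E,V_0)$. By the curve selection lemma \cite{Lo}, there is a real analytic arc that starts at this point and lies in the set for small $t>0$. Differentiate $(\sh(k)-\lambda)V=0$ along the arc, multiply by $V^*$, and take the trace. This gives $\dot\lambda=\dot k\cdot\Tr V^*\nabla\sh(k)V=0$. So $\lambda\equiv E$ along the arc, a contradiction.
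\end{proof}

\subsection{A Trace Estimate}

The next lemma is local in the boson momentum. For this reason we never have to patch velocity fields together.

\begin{lemma}\label{Lem-HS}
Let $\sh$ be a smooth Hermitian $n\times n$ matrix function near $k_0$, with $\partial_1\sh(k_0)>0$. There is a ball around $k_0$ with the following property. Let $M$ be thin, and let $X\colon\cM\to L^2(\RR^\nu;\CC^n)$ be bounded, with values supported in the ball. Put $F=\sh X-XM$. If $\partial_1F$ is Hilbert-Schmidt, then so is $X$.
\end{lemma}

\begin{proof}
Cut off the remainder in the first order Taylor expansion of $\sh$ at a small scale. We may then assume that $\sh$ is an affine function plus a function in $C_0^\infty(\RR^\nu)$, and that $\partial_1\sh\ge2b>0$ everywhere. This leaves $\sh$ unchanged on a ball around $k_0$.

Let $x=\ri\partial_1$, $A=\ell\arctan(x/\ell)$ and $\rho=\la x/\ell\ra^{-1}$. We claim that
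\begin{equation}\label{PosComm}
\ri[\sh,A]\ge b\rho^2\qquad\text{for large }\ell .
\end{equation}
The affine part of $\sh$ contributes exactly its derivative times $\rho^2$. For the other part, fix $k_2,\dots,k_\nu$ and pass to the spectral representation of $x$. There its derivative is convolution with a Schwartz function $\kappa$, and its commutator has the kernel
\[
\kappa(x-x')\frac{A(x)-A(x')}{x-x'}=\rho(x)\kappa(x-x')\rho(x')\frac{\theta}{\sin\theta},\qquad\theta=\arctan\frac x\ell-\arctan\frac{x'}\ell .
\]
We have $0\le\theta/\sin\theta-1\le C|\tan(\theta/2)|\le C|x-x'|/\ell$. By Schur's test, $\ri[\sh,A]=\rho(\partial_1\sh+O(1/\ell))\rho$. This proves \eqref{PosComm}.

Put $Y=\rho X$ and $Y'=\rho^{-1}AF$. Since $\rho(x)^{-1}|A(x)|\le\frac\pi2|x|$, we have $\|Y'\|_{\mathrm{HS}}\le\frac\pi2\|\partial_1F\|_{\mathrm{HS}}$. Using $XM=\sh X-F$, we compute
\begin{equation}\label{CommM}
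\ri[M,X^*AX]=X^*\ri[\sh,A]X+\ri Y^*Y'-\ri(Y')^*Y\ge\frac b2Y^*Y-\frac2b(Y')^*Y' .
\end{equation}

Let $\phi_1,\dots,\phi_r\in\cM$ be orthonormal, and cover $\sigma(M)$ by finitely many disjoint intervals $I_j$. Let $Q_j$ be the projection onto the span of $\one_{I_j}(M)\phi_1,\dots,\one_{I_j}(M)\phi_r$. Then $Q=\sum_jQ_j$ is a finite rank projection whose range contains the $\phi_i$. The trace norm of $[M,Q]$ is at most $2r\sum_j|I_j|$, which can be made arbitrarily small. Multiply \eqref{CommM} by $Q$ on both sides and take the trace. The left-hand side becomes $\ri\Tr([Q,M]X^*AX)$, and in the limit we obtain
\[
\sum_{i=1}^r\|\rho X\phi_i\|^2\le\frac{\pi^2}{b^2}\|\partial_1F\|_{\mathrm{HS}}^2 .
\]
Now let $\ell\to\infty$, and take the supremum over all finite orthonormal families.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm-gen}~\textup{(ii)} and \textup{(iii)}]
Let $E<\Sigma_0^{(2)}(\xi)$ lie outside $\cT^{(1)}(\xi)\cup\mathrm{Exc}(\xi)$. By Lemma~\ref{Lem-HVZ}, the set $\cK_E=\{k\mid E\in\sigma(h(k))\}$ is compact. The function $g$ is of class $H^1$ near this set.

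Let $k_0\in\cK_E$, and take $U$ and $\sh$ from \eqref{Matrix}. The vectors $\Tr(\varrho\nabla\sh(k_0))$, with $\varrho\ge0$ and $\Tr\varrho=1$, form a compact convex set. By \eqref{Analytic} it does not contain the origin. Hence some directional derivative of $\sh$ is positive definite at $k_0$, and Lemma~\ref{Lem-HS} applies after a rotation of the coordinates.

Cover $\cK_E$ by finitely many small balls obtained in this way, with associated $U_i$ and $\sh_i$. Choose smooth functions $\chi_i$, compactly supported in these balls, with $\sum_i\chi_i=1$ near $\cK_E$. Let $f\colon\RR\to[0,1]$ be continuous, equal to one on $[E-2\eps,E+2\eps]$, and supported in $[E-3\eps,E+3\eps]$. For small $\eps$, Lemma~\ref{Lem-HVZ} and the continuity of $h$ in the norm resolvent sense give
\begin{equation}\label{Partition}
f(h(k))=\sum_if(h(k))\chi_i(k)U_i(k)U_i(k)^*\qquad\text{for all }k .
\end{equation}

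Let $K\subset[E-\eps,E+\eps]$ be a compact null set, let $\Psi$ be as in \eqref{Psi}, and put $X=\ba\Psi$ and $X_i=\chi_iU_i^*X$. By \eqref{Sylvester},
\[
\bigl((\sh_iX_i-X_iM)\phi\bigr)(k)=-\chi_i(k)g(k)U_i(k)^*\Psi\phi .
\]
Here $\chi_ig\in H^1$, and $U_i^*$ is smooth and maps into a finite dimensional space. So the $k$-derivatives of the right-hand side define Hilbert-Schmidt operators. By Lemma~\ref{Lem-HS}, each $X_i$ is compact, and by \eqref{Partition} so is $f(h)X$.

By Lemma~\ref{Lem-Off}, $(1-f(h))X$ maps the unit ball to a tight set. Hence so does $X$, and $\Psi$ is compact by Lemma~\ref{Lem-Tight}. Lemma~\ref{Lem-Crit} now gives (ii). It also gives (iii), since the excluded energies below $\Sigma_0^{(2)}(\xi)$ form a countable set by (i).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} S.~Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{2} (1975), 151--218.

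\bibitem{AMZ} N.~Angelescu, R.~A. Minlos and V.~A. Zagrebnov, \emph{Lower spectral branches of a particle coupled to a Bose field}, Rev. Math. Phys. \textbf{17} (2005), 1111--1142.

\bibitem{CP} R.~W. Carey and J.~D. Pincus, \emph{Unitary equivalence modulo the trace class for self-adjoint operators}, Amer. J. Math. \textbf{98} (1976), 481--514.

\bibitem{DG} J.~Derezi\'nski and C.~G\'erard, \emph{Asymptotic completeness in quantum field theory. Massive Pauli-Fierz Hamiltonians}, Rev. Math. Phys. \textbf{11} (1999), 383--450.

\bibitem{Do} R.~G. Douglas, \emph{On majorization, factorization, and range inclusion of operators on Hilbert space}, Proc. Amer. Math. Soc. \textbf{17} (1966), 413--415.

\bibitem{DS} M.~Duerinckx and C.~Shirley, \emph{Cherenkov radiation with massive bosons and quantum friction}, arXiv:2204.00557.

\bibitem{DM} W.~Dybalski and J.~S. M{\o}ller, \emph{The translation invariant massive Nelson model: III. Asymptotic completeness below the two-boson threshold}, Ann. Henri Poincar\'e \textbf{16} (2015); arXiv:1210.6645.

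\bibitem{EMR} M.~Engelmann, J.~S. M{\o}ller and M.~G. Rasmussen, \emph{Local spectral deformation}, arXiv:1508.03474.

\bibitem{FrH} H.~Fr\"ohlich, \emph{Electrons in lattice fields}, Adv. Phys. \textbf{3} (1954), 325--362.

\bibitem{FrJ} J.~Fr\"ohlich, \emph{Existence of dressed one electron states in a class of persistent models}, Fortschr. Phys. \textbf{22} (1974), 159--198.

\bibitem{Ge} C.~G\'erard, \emph{On the existence of ground states for massless Pauli-Fierz Hamiltonians}, Ann. Henri Poincar\'e \textbf{1} (2000), 443--459.

\bibitem{GN} C.~G\'erard and F.~Nier, \emph{The Mourre theory for analytically fibered operators}, J. Funct. Anal. \textbf{152} (1998), 202--219.

\bibitem{GS} R.~Griesmaier and J.~Sylvester, \emph{Uncertainty principles for inverse source problems, far field splitting and data completion}, arXiv:1607.05678.

\bibitem{Ho1} L.~H\"ormander, \emph{Lower bounds at infinity for solutions of differential equations with constant coefficients}, Israel J. Math. \textbf{16} (1973), 103--116.

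\bibitem{Ho2} L.~H\"ormander, \emph{An introduction to complex analysis in several variables}, third ed., North-Holland, 1990.

\bibitem{LMM} J.~Lampart, D.~Mitrouskas and K.~My\'sliwy, \emph{On the global minimum of the energy-momentum relation for the polaron}, Math. Phys. Anal. Geom. \textbf{26} (2023), Article 17.

\bibitem{LY} E.~H. Lieb and K.~Yamazaki, \emph{Ground-state energy and effective mass of the polaron}, Phys. Rev. \textbf{111} (1958), 728--733.

\bibitem{Lo} S.~{\L}ojasiewicz, \emph{Ensembles semi-analytiques}, IHES lecture notes, 1965.

\bibitem{Mi} R.~A. Minlos, \emph{Lower branch of the spectrum of a fermion interacting with a bosonic gas (polaron)}, Theoret. and Math. Phys. \textbf{92} (1992), 869--877.

\bibitem{Mit} D.~Mitrouskas, \emph{Absence of excited bound states for all fibers of the Fr\"ohlich polaron at weak coupling}, arXiv:2611.09586.

\bibitem{MS} D.~Mitrouskas and R.~Seiringer, \emph{Ubiquity of bound states for the strongly coupled polaron}, Pure Appl. Anal. \textbf{5} (2023), 973--1008.

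\bibitem{M1} J.~S. M{\o}ller, \emph{The translation invariant massive Nelson model: I. The bottom of the spectrum}, Ann. Henri Poincar\'e \textbf{6} (2005), 1091--1135.

\bibitem{M2} J.~S. M{\o}ller, \emph{The polaron revisited}, Rev. Math. Phys. \textbf{18} (2006), 485--517.

\bibitem{MR} J.~S. M{\o}ller and M.~G. Rasmussen, \emph{The translation invariant massive Nelson model: II. The continuous spectrum below the two-boson threshold}, Ann. Henri Poincar\'e \textbf{14} (2013), 793--852; arXiv:1207.6729.

\bibitem{Ne} E.~Nelson, \emph{Interaction of nonrelativistic particles with a quantized scalar field}, J. Math. Phys. \textbf{5} (1964), 1190--1197.

\bibitem{Re} F.~Rellich, \emph{\"Uber das asymptotische Verhalten der L\"osungen von $\Delta u+\lambda u=0$ in unendlichen Gebieten}, Jber. Deutsch. Math.-Verein. \textbf{53} (1943), 57--65.

\bibitem{Sch} T.~Schmidt, \emph{The Fr\"ohlich polaron at large total momentum in $d=3$}, arXiv:2610.16081.

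\bibitem{Vo} D.~Voiculescu, \emph{Some results on norm-ideal perturbations of Hilbert space operators}, J. Operator Theory \textbf{2} (1979), 3--37.

\end{thebibliography}
\end{document}
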